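\documentclass[reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{Global well-posedness of the Benjamin-Ono equation for bounded initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
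We prove that the Benjamin-Ono equation is well-posed in $H^s(\R)+H^\sigma(\T)$ if and only if $s>-\frac12$ and $\sigma\geq s+1$, and that it is then globally well-posed. A forced Benjamin-Ono equation on a bounded background is shown to be globally well-posed in $H^s(\R)$ for all $s>-\frac12$. We also construct a global flow on all bounded H\"older continuous data, with no assumption of decay, periodicity or smallness. The underlying a priori bound fails for data that are merely continuous.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real-valued solutions of the Benjamin-Ono equation
\begin{equation}\label{eq_bo}
\phi_t+\cH\phi_{xx}+(\phi^2)_x=0,\qquad \phi(0)=\phi_0,
\end{equation}
on the line, where $\cH$ is the Hilbert transform, with symbol $-i\,\mathrm{sgn}$. This model for internal waves in deep water \cite{Ben,DA,Ono} is globally well-posed in $H^s(\T)$ \cite{GKT} and in $H^s(\R)$ \cite{KLV} for $s>-\frac12$. Much less is known for data that are neither decaying nor periodic, since the conserved quantities are then infinite.

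J\"ockel \cite{Joc} approached such data by writing $\phi=u+b$ with a bounded background $b$. This leads to
\begin{equation}\label{eq_split}
u_t+\cH u_{xx}+(u^2)_x+2(ub)_x+f=0,\qquad u(0)=u_0 .
\end{equation}
(The factor $2$ is absent in \cite{Joc}, which amounts to rescaling $b$.) His main theorem gives local well-posedness of \eqref{eq_split} in $H^s(\R)$ for $\frac12<s\leq2$, provided that
\begin{equation}\label{as_joc}
b\in L^\infty_tB^{3+\varepsilon}_{\infty,\infty}\cap C_tC^2,\qquad f\in L^\infty_tH^{3+\varepsilon}\cap C_tL^2 .
\end{equation}
It implies local well-posedness of \eqref{eq_bo} in $H^s(\R)+H^\sigma(\T)$ for these $s$ and $\sigma>\frac72$.

Our first theorem is global in time and covers the optimal range of $s$. Put
\[
f_b:=b_t+\cH b_{xx}+(b^2)_x,\qquad g:=f_b-f,
\]
so that $u+b$ solves \eqref{eq_bo} with right-hand side $g$. Let $H^\sigma_\ul$ be the uniformly local Sobolev space (see Section \ref{ss_fs}). Fix $T>0$ and
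\[
s>-\tfrac12,\qquad \sigma>\tfrac32,\qquad \sigma\geq s+1,\qquad m:=\max\{0,\lceil s\rceil-1\}.
\]
Let $\cD^{s,\sigma}_T$ be the set of real-valued triples $(u_0,b,f)$ with
\begin{equation}\label{as_data}
\begin{cases}
u_0\in H^s(\R),\quad b\in C([0,T];H^\sigma_\ul),\quad f\in L^1([0,T];H^s(\R)),\\
g\in L^1([0,T];B^1_{\infty,1}\cap H^m_\ul).
\end{cases}
\end{equation}
Sizes and distances in $\cD^{s,\sigma}_T$ are measured by the norms in the first line together with the norm of $g$ in $L^1([0,T];L^\infty\cap H^m_\ul)$. A real-valued function $\phi$ is called \emph{regular} if $\partial_x^k\phi$ and $\partial_x^k\phi_t$ lie in $L^1([0,T];L^\infty)$ for all $k\geq0$. A triple is regular if $b$ is regular, $u_0\in H^\infty$, and $f\in L^1([0,T];H^k)$ for all $k$.

\begin{thm}\label{t_main}
Let $T>0$ be arbitrary and let $s,\sigma$ be as above.

$(a)$ For every regular triple, \eqref{eq_split} has a unique solution $u\in C([0,T];H^\infty(\R))$.

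$(b)$ The map $(u_0,b,f)\mapsto u$ has a unique continuous extension
\[
\mathcal{L}^s_T:\cD^{s,\sigma}_T\to C([0,T];H^s(\R)).
\]
\end{thm}

For $s\leq 2$ and $\sigma=3$, the conditions on $b,f,g$ follow from \eqref{as_joc} and $b_t\in L^1_tB^1_{\infty,1}$. This time regularity of $b$ is not required in \cite{Joc}, and we have not been able to remove it; see Remark \ref{r_rough}. It is no restriction in the applications given there. Indeed, $b=0$ in Matsuno's model of bottom topography \cite{Mat}, and $g=0$ whenever $u+b$ is meant to solve \eqref{eq_bo}. The choice $f=f_b$ gives:

\begin{cor}\label{c_bore}
Let $s,\sigma$ be as above, $b\in C([0,T];H^\sigma_\ul)$, and $f_b\in L^1([0,T];H^s(\R))$. Then \eqref{eq_bo} is well-posed on $[0,T]$ in $b+H^s(\R)$. In particular, if $b\in L^\infty(\R)$ is independent of time and $b_x\in H^\infty(\R)$, for instance $b=\tanh$, then \eqref{eq_bo} is globally well-posed in $b+H^s(\R)$ for all $s>-\frac12$.
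\end{cor}

For periodic backgrounds we determine the exact range. Here well-posedness means that the solution map on $H^\infty(\R)+H^\infty(\T)$ extends continuously, near every datum, to a map into $C([-T,T];H^s(\R)+H^\sigma(\T))$ for some $T>0$. It is global if every $T$ is allowed.

\begin{thm}\label{t_per}
Let $s,\sigma\in\R$. Equation \eqref{eq_bo} is well-posed in $H^s(\R)+H^\sigma(\T)$ if and only if $s>-\frac12$ and $\sigma\geq s+1$. In this case it is globally well-posed.
\end{thm}

The last theorem assumes no structure at all. Let $\cB^\sigma$ be the space defined by
\[
\|\phi\|_{\cB^\sigma}:=\sup_{K}\sup_{y\in\R}K^\sigma\|P_K\phi\|_{L^2(y,y+1)},
\]
where $P_K$ are the Littlewood-Paley projectors. It contains $H^\sigma_\ul$ and the H\"older space $C^\sigma:=B^\sigma_{\infty,\infty}$.

\begin{thm}\label{t_bdd}
$(a)$ Let $\sigma>0$. The solution map of \eqref{eq_bo} on $H^\infty(\R)$ has a unique extension $\Psi:\cB^\sigma\to C(\R;\cS')$ with the following property: if $\phi_{0,n}$ is bounded in $\cB^\sigma$ and tends to $\phi_0$ in $\cS'$, then $\Psi(\phi_{0,n})\to\Psi(\phi_0)$ in $C([-T,T];\cS')$ for all $T$. The function $\phi=\Psi(\phi_0)$ satisfies
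\begin{equation}\label{e_bdd}
\sup_{|t|\leq T}\|\phi(t)\|_{\cB^{\sigma-1/2}}\leq C(\sigma,T,\|\phi_0\|_{\cB^\sigma}).
\end{equation}
If $\sigma>\frac12$, it solves \eqref{eq_bo} in the sense of distributions.

$(b)$ If $\alpha>\frac12$, every distributional solution $\phi\in L^\infty([0,T];C^\alpha)\cap C([0,T];\cS')$ coincides with $\Psi(\phi(0))$.

$(c)$ There is a uniformly convergent sequence of data in $C_c^\infty(\R)$ whose solutions satisfy $\int_\R\phi_n(1,x)(1+x^2)^{-1}dx\to\infty$.
\end{thm}

By $(c)$, estimate \eqref{e_bdd} fails for $\sigma=0$, whatever loss of derivatives is allowed. Let $C_b^\infty$ be the Fr\'echet space of smooth functions that are bounded together with all derivatives.

\begin{cor}\label{c_bdd}
Equation \eqref{eq_bo} is globally well-posed in $C_b^\infty$. If $\sigma>1$ and $\phi_0\in C^\sigma$ is almost periodic, then $\phi=\Psi(\phi_0)$ is almost periodic in $x$ at all times. If $\phi_0(x)=h_0(\omega x)$ with $h_0\in C^\sigma(\T^d)$ and any $\omega\in\R^d$, then $\phi(t,x)=h(t,\omega x)$ with $h\in C(\R\times\T^d)$.
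\end{cor}

\subsection{Review of the literature}
The closest earlier work is \cite{Joc}. Before it, I\'orio, Linares, and Scialom \cite{ILS} treated bore-like data, locally for $s>\frac32$ and globally for $s\geq2$. Gallo \cite{Gal} treated Zhidkov spaces, locally for $s>\frac54$ and globally for $s\geq\frac32$. For the Korteweg-de Vries equation, sharp results on a background are due to Laurens \cite{Lau}.

For quasi-periodic data, local solutions were constructed by Aitzhan and Ambrose \cite{AA} and by Papenburg \cite{Pap}; see also Wang \cite{Wan} on long-time well-posedness. To our knowledge, global existence for general smooth quasi-periodic data was open; compare the discussion in \cite{Pap}. The works \cite{AA,Pap} also control the regularity of $h$ transversal to $\omega$, which we do not address.

Ill-posedness was known in $H^s(\R)$ for $s<-\frac12$ \cite{BL,KLV} and in $H^{-1/2}(\T)$ \cite{GKT}. Theorem \ref{t_per} includes the endpoint $H^{-1/2}(\R)$, for which we know of no earlier reference.

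We use the Lax pair of \cite{BK,Nak}, in the normalization of Killip, Laurens, and Vi\c{s}an \cite{KLV}. Our starting point is the conjugation identity behind G\'erard's explicit formula \cite{Ger}. That formula was extended to $L^2$ data by Chen \cite{Che}, and the corresponding unitary propagator was studied for $L^2$ solutions by Badreddine, Killip, and Vi\c{s}an \cite{BKV}; see \cite{GGM2} for a survey. Our bootstrap in Sobolev norms with a large parameter follows \cite{KLV}.

\subsection{Sketch of the proof}
Let $L_t$ be the Lax operator of $\phi(t)$, let $U(t)$ be the propagator of its Lax partner, and let $X$ be multiplication by $x$. We extend $U(t)$ by the identity on negative frequencies. Then $X(t)=U(t)^*XU(t)$ is self-adjoint on $L^2(\R)$, and it obeys Newton's equation
\[
\ddot X(t)=2\Pi\, g(t,X(t))\,\Pi,\qquad X(0)=X,\qquad \dot X(0)=2L_0,
\]
where $\Pi$ projects to positive frequencies. For $g=0$ this is a version of G\'erard's identity on the whole line. We use it in three ways.

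First, functions in $B^1_{\infty,1}$ are operator Lipschitz, so this equation determines $X(t)$, and hence $U(t)$. This replaces all estimates for differences of solutions. Since $\Pi u$ solves a linear integral equation involving $U$, Theorem \ref{t_main} follows.

Second, for $g=0$ we have $\phi(t)=2\operatorname{Re}(U(t)\phi_0)-\phi_0$. The identity $X(t)=X+2tL_0$ shows that $U(t)^*$ spreads frequency $K$ over a distance $O(K)$, with a constant that involves only $\phi_0$. The resulting inequality for the norm of $\phi(t)$ is sublinear, so it closes for all times and without smallness.

Third, the operators $X(t)$ of $u+b$ and of a periodic solution $b$ differ by $2t\Pi u_0\Pi$. This gives a formula for $u$ that is bilinear in $u_0$ and $b$, from which we reach the endpoint $\sigma=s+1$.

\subsection{Structure of the paper}
Section \ref{s_pre} contains the function spaces and the algebraic identities. Section \ref{s_prop} proves bounds and convergence for the propagators, and Section \ref{s_ap} proves three a priori estimates. The well-posedness results follow in Section \ref{s_p}. The counterexamples are in Section \ref{s_ce}.

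\section{Preliminaries}\label{s_pre}

The norm and inner product of $L^2(\R)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$, the Fourier transform is unitary, and $\T=\R/2\pi\mathbb{Z}$. The projectors $P_K$, $K\in\{1,2,4,\dots\}$, are inhomogeneous and have smooth real even symbols. We set
\[
D=-i\partial_x,\quad \Pi=1_{\{D\geq0\}},\quad D_+=D\Pi,\quad D_-=D-D_+,\quad S_\eta=e^{i\eta X},
\]
and $\psi_+=\Pi\psi$, $\psi_-=\psi-\psi_+$. The spaces $H^r_\pm$ and $L^2_\pm$ are defined accordingly. By the symmetry $\phi(t,x)\mapsto\phi(-t,-x)$, it suffices to consider $t\geq0$.

\subsection{Function spaces}\label{ss_fs}
Let $H^s_\ul$ be the closure of $C_b^\infty$ in the norm $\sup_y\|\chi(\cdot-y)\phi\|_{H^s}$, where $0\neq\chi\in C_c^\infty$ is fixed. We have $\cB^\sigma\subset C^{\sigma-1/2}$, and $\cB^\sigma\subset H^{s}_\ul$ for $s<\sigma$. The operators $D_\pm$ and $|D|$ have kernels of size $O(x^{-2})$ at infinity. Hence they preserve $C_b^\infty$ and map $H^s_\ul$ to $H^{s-1}_\ul$. For $\kappa\geq1$ we put $\|\psi\|_{H^r_\kappa}=\|(|D|+\kappa)^r\psi\|$, and we use $\kappa=1$ for the norm of $H^r$.

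\subsection{Product estimates}
The Sobolev product rule and a partition of unity give
\begin{equation}\label{e_prod}
\|\phi\psi\|_{H^c}\lesssim\|\phi\|_{H^a_\ul}\|\psi\|_{H^{a'}}
\quad\text{if } a+a'\geq0,\ c\leq\min\{a,a'\},\ c<a+a'-\tfrac12 .
\end{equation}
Throughout, $s_0\in(-\frac12,0)$ and $\rho\in(\frac14-\frac{s_0}2,\frac12)$. Two special cases of \eqref{e_prod} are
\begin{align}
\|\phi\psi\|_{H^{-\rho}}&\lesssim\|\phi\|_{H^{s_0}_\ul}\|\psi\|_{H^\rho},\label{e_rho}\\
\|\phi\psi\|_{H^{r-1}}&\lesssim\|\phi\|_{H^s_\ul}\|\psi\|_{H^r}\qquad\text{for } s>-\tfrac12,\ -s\leq r\leq s+1.\label{e_one}
\end{align}
From \eqref{e_rho} we obtain
\begin{equation}\label{e_small}
|\langle\phi\psi,\psi\rangle|\lesssim\min\big\{\kappa^{2\rho-1}\|\phi\|_{H^{s_0}_\ul},\ \kappa^{-\frac12-s_0}\|\phi\|_{H^{s_0}_\kappa}\big\}\|\psi\|_{H^{1/2}_\kappa}^2,
\end{equation}
where the second bound follows from the case $\kappa=1$ by scaling. Moreover, if $\phi_n$ is bounded in $H^{s_0}_\ul$ and tends to $\phi$ in $\cS'$, then
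\begin{equation}\label{e_rel}
\phi_n\psi\to\phi\psi\text{ in }H^{-\rho},\text{ uniformly for $\psi$ in compact subsets of }H^\rho.
\end{equation}
For $\psi\in C_c^\infty$ this is Rellich's theorem, as $-\rho<s_0$. The general case follows from \eqref{e_rho}.

The background will enter through the operator
\[
\cN_bu:=2u_+D_+b+2D_+(bu_-).
\]

\begin{lem}\label{l_N}
If $\sigma>\frac32$ and $-\frac12<r\leq\sigma-1$, then $\|\cN_bu\|_{H^r}\lesssim\|b\|_{H^\sigma_\ul}\|u\|_{H^r}$. For $r=s_0$ the same bound holds in $H^{s_0}_\kappa$, uniformly in $\kappa\geq1$.
\end{lem}

\begin{proof}
The first term is covered by \eqref{e_prod}. For the second, write $\Pi(bu_-)=\sum_N\Pi(P_Nb\,P_{\leq8N}u_-)$, where the $N$-th term has frequency $O(N)$. Let $I_j=(j,j+1)$. We have $r+1>0$, $r+1-\sigma\leq0$, and $\sum_NN^{2\sigma}\|P_Nb\|_{L^2(I_j)}^2\lesssim\|b\|_{H^\sigma_\ul}^2$. Therefore
\begin{align*}
\|\Pi(bu_-)\|_{H^{r+1}}^2&\lesssim\sum_NN^{2r+2}\|P_Nb\,P_{\leq8N}u_-\|^2\\
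&\lesssim\|b\|_{H^\sigma_\ul}^2\sum_j\Big(\sum_KK^{r+1-\sigma}\|P_Ku_-\|_{L^\infty(I_j)}\Big)^2.
\end{align*}
By Bernstein's inequality, the $\ell^2_j$-norm of $\|P_Ku_-\|_{L^\infty(I_j)}$ is $O(K^{\frac12-r}\|u\|_{H^r})$. The sum in $K$ converges because $\sigma>\frac32$. For the last claim, apply the bound with $r=0$ to $1_{\{|D|\leq\kappa\}}u$ and with $r=s_0$ to the remainder.
\end{proof}

\subsection{The Lax pair}
For real $\phi$ we define, on all of $L^2(\R)$,
\begin{equation}\label{d_lax}
T_\phi=\Pi\phi\Pi,\qquad L_\phi=D_++T_\phi,\qquad M_\phi=\Pi\big(D^2+\phi D+D\phi-(|D|\phi)\big)\Pi .
\end{equation}
Here $\phi D+D\phi$ is a sum of compositions and $(|D|\phi)$ is a multiplication operator. For $\phi\in C_b^\infty$ we have
\begin{equation}\label{e_M}
M_\phi=L_\phi^2-T_\phi^2-T_{|D|\phi}=D_+^2+2\Pi\big(\phi D+(D_-\phi)\big)\Pi .
\end{equation}
For $\phi\in H^\infty$ this becomes
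\begin{equation}\label{e_Mdec}
M_\phi=D_+^2+2\phi_+D_++2D_+\phi_-,\qquad L_\phi=D_++\phi_+\Pi+\Pi\phi_-,
\end{equation}
where all products are compositions.

Let $\phi$ be any regular function. We call $g=\phi_t+\cH\phi_{xx}+(\phi^2)_x$ its \emph{defect} and write $L_t=L_{\phi(t)}$. The operator $M_\phi$ is symmetric, and its commutator with $\langle D\rangle^k$ has order $k$. By the energy method, $i\partial_t\psi=M_{\phi(t)}\psi$ therefore has a unitary propagator $U(t,\tau)$ that is strongly continuous on every $H^k$. It commutes with $\Pi$ and is the identity on $L^2_-$. We set $U(t)=U(t,0)$ and $\cZ=\{\psi\in H^1:X\psi\in L^2\}$.

\begin{lem}\label{l_heis}
Let $\phi$ be regular with defect $g$. On $H^1$ we have
\begin{equation}\label{e_L}
L_tU(t,\tau)=U(t,\tau)L_\tau+\int_\tau^tU(t,\tau')T_{g(\tau')}U(\tau',\tau)\,d\tau'.
\end{equation}
Moreover, $U(t)\cZ=\cZ$, and on $\cZ$ we have
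\begin{equation}\label{e_X}
U(t)^*XU(t)=X+2tL_0+\cR(t),\quad \cR(t):=2\int_0^t(t-\tau)U(\tau)^*T_{g(\tau)}U(\tau)\,d\tau .
\end{equation}
\end{lem}

\begin{proof}
The bounded function $D_+\phi$ has spectrum in $[0,\infty)$, and $D_-\phi=-\overline{D_+\phi}$. Hence $T_\phi T_{D_+\phi}=T_{\phi D_+\phi}$ and $T_{D_-\phi}T_\phi=T_{\phi D_-\phi}$. The first expression in \eqref{e_M} and $[D_+,T_\phi]=T_{D\phi}$ give
\[
[M_\phi,L_\phi]=T_{D|D|\phi}+2T_\phi T_{D_+\phi}+2T_{D_-\phi}T_\phi=T_{D|D|\phi+D(\phi^2)}.
\]
Thus $\partial_tL_t+i[M_\phi,L_t]=T_g$, which is \eqref{e_L}.

Next, we claim that on $H^2$
\[
[M_\phi,S_\eta]=2\int_0^\eta S_{\eta-\theta}L_\phi S_\theta\,d\theta .
\]
For $\phi\in H^\infty$, this follows from \eqref{e_Mdec} and $\partial_\eta(S_{-\eta}D_+S_\eta)=S_{-\eta}\Pi S_\eta$. For $\phi\in C_b^\infty$, apply it to $\chi(\cdot/n)\phi$ with $\chi\in C_c^\infty$, $\chi(0)=1$. The coefficients in \eqref{d_lax} converge boundedly and pointwise, so the identity passes to the limit. Consequently, for $\psi\in H^1$ and $\eta\to0$,
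\[
U(t)^*\frac{S_\eta-1}{i\eta}U(t)\psi-\frac{S_\eta-1}{i\eta}\psi\to2\int_0^tU(\tau)^*L_\tau U(\tau)\psi\,d\tau\quad\text{in }L^2 .
\]
So $X\psi\in L^2$ if and only if $XU(t)\psi\in L^2$. Inserting \eqref{e_L} gives \eqref{e_X}.
\end{proof}

The set $\cZ$ is a core for $U(t)^*XU(t)$, and the case $\phi=0$ shows that it is a core for $e^{itD_+^2}Xe^{-itD_+^2}$. If $g=0$, we therefore have the identity of self-adjoint operators
\begin{equation}\label{e_Xsa}
U(t)^*XU(t)=e^{itD_+^2}Xe^{-itD_+^2}+2tT_{\phi(0)}.
\end{equation}

Now let $u\in C([0,T];H^\infty)$ solve \eqref{eq_split} with regular data. Then $\phi=u+b$ is regular with defect $f_b-f$. By \eqref{e_M},
\[
D^2u_++D_+(u^2+2ub)=M_\phi u_++\cN_bu .
\]
Hence $i\partial_tu_+=M_\phi u_++\cN_bu-if_+$, that is,
\begin{equation}\label{e_duh}
u_+(t)=U(t)u_+(0)-\int_0^tU(t,\tau)\big(i\cN_bu+f_+\big)(\tau)\,d\tau .
\end{equation}
As $u$ is real, $u=2\operatorname{Re}u_+$.

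\section{Estimates for the propagator}\label{s_prop}

We prove a bound and a convergence result. Strong convergence of propagators is always understood to be uniform in $t,\tau\in[0,T]$.

\begin{lem}\label{l_U}
Let $\phi$ be regular with defect $g$.

$(a)$ Suppose that $\kappa\geq1+\|g\|_{L^1L^\infty}$ and
\begin{equation}\label{e_form}
|\langle\phi(t)\psi,\psi\rangle|\leq\tfrac12\|\psi\|_{H^{1/2}_\kappa}^2\qquad\text{for all }t,\psi .
\end{equation}
Then $\|U(t,\tau)\|_{H^r_\kappa\to H^r_\kappa}\leq3$ for $|r|\leq\frac12$.

$(b)$ Let $s>-\frac12$ and $\|\phi\|_{L^\infty H^s_\ul}+\|g\|_{L^1L^\infty}\leq R$. Then $\|U(t,\tau)\|_{H^r\to H^r}\lesssim_R1$ for $|r|\leq\frac12$. This bound holds for all $|r|\leq s+1$ if $g=0$, and also if $s$ is an integer and $\|g\|_{L^1H^s_\ul}\leq R$.
\end{lem}

\begin{pro}\label{p_stab}
Let $\phi_n$ be regular, with defects $g_n$ and propagators $U_n$. Suppose that $\phi_n$ is bounded in $L^\infty([0,T];H^{s_0}_\ul)$, that $\phi_n(0)$ converges in $\cS'$, and that $g_n\to g$ in $L^1([0,T];L^\infty)$, where $g\in L^1([0,T];B^1_{\infty,1})$.

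$(a)$ $U_n(t,\tau)$ converges strongly on $H^r$ for $|r|<\frac12$.

$(b)$ $\phi_n$ converges in $C([0,T];\cS')$.

$(c)$ Let $k\geq0$ be an integer. If in addition $\phi_n$ converges in $C([0,T];H^k_\ul)$ and $g_n$ converges in $L^1([0,T];H^k_\ul)$, then $U_n(t,\tau)$ converges strongly on $H^r$ for $|r|\leq k+1$.
\end{pro}

By interlacing two sequences, we see that the limits depend only on $g$ and $\lim\phi_n(0)$. The proof uses Peller's theorem \cite{Pel,AP}: if $A$ is self-adjoint and $B$ is bounded and self-adjoint, then
\begin{equation}\label{e_pel}
\|g(A+B)-g(A)\|_{L^2\to L^2}\lesssim\|g\|_{B^1_{\infty,1}}\|B\|_{L^2\to L^2}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{l_U}]
For $\psi\in H^1_+$ and $U=U(t,\tau)$, \eqref{e_L} and \eqref{e_form} give
\[
\tfrac12\|U\psi\|_{H^{1/2}_\kappa}^2\leq\langle(L_t+\kappa)U\psi,U\psi\rangle\leq\langle(L_\tau+\kappa)\psi,\psi\rangle+\kappa\|\psi\|^2\leq\tfrac52\|\psi\|_{H^{1/2}_\kappa}^2 .
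\]
Duality and interpolation yield $(a)$. Together with \eqref{e_small}, this gives the first claim in $(b)$.

Let $\frac12\leq r\leq s+1$ and $0<\delta<\min\{1,s+\frac12\}$. By \eqref{e_prod}, $T_\phi$ maps $H^{r-\delta}$ to $H^{r-1}$. Hence $T_\phi(D+\kappa)^{-1}$ has norm $O(R\kappa^{-\delta})$ on $H^{r-1}_+$, and $L_t+\kappa:H^r_+\to H^{r-1}_+$ is an isomorphism for large $\kappa=\kappa(R)$. By \eqref{e_L}, on $H^r_+$,
\begin{equation}\label{e_ind}
U(t,\tau)=(L_t+\kappa)^{-1}\Big[U(t,\tau)(L_\tau+\kappa)+\int_\tau^tU(t,\tau')T_gU(\tau',\tau)\,d\tau'\Big].
\end{equation}
So a bound on $H^{r-1}$ implies a bound on $H^r$, provided that the norm of $T_g$ on $H^{r-1}$ is integrable in time. This is trivial if $g=0$. If $s$ is an integer, it holds for $r=1,\dots,s+1$ by the assumptions on $g$ and \eqref{e_prod}. Induction, duality and interpolation finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p_stab}]
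\emph{Compactness.} By Lemma \ref{l_U}, $U_n(t,\tau)$ is uniformly bounded on $H^r$ for $|r|\leq\frac12$. Fix $F\in\cS$. Then $U_n(t)F$ and $U_n(t)^*F$ are bounded in $H^{1/2}$. Let $B_n=2tL_{\phi_n(0)}+\cR_n(t)$, which is bounded from $H^{1/2}$ to $H^{-1/2}$ by \eqref{e_one}. By \eqref{e_X},
\[
XU_nF=U_n(XF+B_nF),\qquad XU_n^*F=U_n^*XF-B_nU_n^*F .
\]
Both are bounded in $H^{-1/2}$. Hence $U_n(t)F$ and $U_n(t)^*F$ stay in a compact subset of $H^\rho$.

Moreover, $\partial_tU_n^*F=iU_n^*M_{\phi_n}F$ is bounded in $H^{-1/2}$. To see this, use \eqref{e_M} and \eqref{e_rho}, and note that
\[
\|\Pi((D_-\phi_n)P_KF_+)\|\lesssim\|P_{\leq8K}D_-\phi_n\|_{L^\infty}\|P_KF\|\lesssim K^2\|P_KF\|.
\]
By the Arzel\`a-Ascoli theorem, every subsequence has a further subsequence along which $U_n(t)^*$ converges strongly on $L^2$. Then $U_n(t)$ converges weakly, and hence strongly by the compactness above. The limit $U(t)$ is unitary, commutes with $\Pi$, and is the identity on $L^2_-$.

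\emph{Uniqueness of the limit.} Let $U$ and $U'$ be two such limits, along indices $n$ and $n'$. Put $X(t)=U(t)^*XU(t)$. Then $\cR_n(t)$ converges strongly to
\[
\cR(t)=2\int_0^t(t-\tau)\,\Pi\, g(\tau,X(\tau))\,\Pi\,d\tau .
\]
Define $X'(t)$ and $\cR'(t)$ in the same way. For $F,G\in\cS$, \eqref{e_X} gives
\begin{multline*}
\langle U_n^*XF,U_{n'}^*G\rangle-\langle U_n^*F,U_{n'}^*XG\rangle\\
=\big\langle\big(2tT_{\phi_n(0)-\phi_{n'}(0)}+\cR_n-\cR_{n'}\big)U_n^*F,U_{n'}^*G\big\rangle .
\end{multline*}
The term with $\phi_n(0)-\phi_{n'}(0)$ tends to zero by \eqref{e_rel}. Thus
\[
\langle X(t)\psi,\psi'\rangle-\langle\psi,X'(t)\psi'\rangle=\langle(\cR(t)-\cR'(t))\psi,\psi'\rangle
\]
for $\psi\in U(t)^*\cS$ and $\psi'\in U'(t)^*\cS$. These sets are cores for $X(t)$ and $X'(t)$, so $X(t)=X'(t)+\cR(t)-\cR'(t)$ as self-adjoint operators. Now \eqref{e_pel} yields
\[
\|\cR(t)-\cR'(t)\|_{L^2\to L^2}\lesssim T\int_0^t\|g(\tau)\|_{B^1_{\infty,1}}\|\cR(\tau)-\cR'(\tau)\|_{L^2\to L^2}\,d\tau .
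\]
By Gronwall's lemma, $\cR=\cR'$, and so $X(t)=X'(t)$. For $F\in L^2_-$ and $\eta\in\R$ we obtain
\[
U(t)^*S_\eta F=e^{i\eta X(t)}F=U'(t)^*S_\eta F .
\]
The vectors $S_\eta F$ are dense in $L^2$, so $U=U'$. Hence the whole sequence converges strongly on $L^2$. Interpolation and density give $(a)$.

For $(b)$, let $t_n\to t$ and let $\phi_*$ be a limit point of $\phi_n(t_n)$ in $\cS'$. By $(a)$ and \eqref{e_rel}, we can pass to the limit in \eqref{e_L}:
\[
L_{\phi_*}U(t)F=U(t)L_{\lim\phi_n(0)}F+\int_0^tU(t,\tau)T_gU(\tau)F\,d\tau,\qquad F\in\cS .
\]
Since $U(t)\cS$ is dense in $H^\rho$, this determines $T_{\phi_*}$, and hence $\phi_*$. So $\phi_n(t_n)$ converges to a limit that depends only on $t$, which proves $(b)$.

In the situation of $(c)$, the operators $L_{\phi_n(t)}+\kappa:H^r_+\to H^{r-1}_+$ and their inverses converge in norm for $r=1,\dots,k+1$, uniformly in $t$. By \eqref{e_ind} and dominated convergence, strong convergence on $H^{r-1}$ implies strong convergence on $H^r$. The remaining values of $r$ follow by interpolation and density.
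\end{proof}

\section{A priori estimates}\label{s_ap}

We prove one estimate for each of the three theorems. The solutions are smooth, so all norms are finite and continuous in time.

\begin{lem}\label{l_ap1}
Let $(u_0,b,f)$ be regular and of size at most $R$ in $\cD^{s,\sigma}_T$. If $T'\leq T$ and $u\in C([0,T'];H^\infty)$ solves \eqref{eq_split}, then $\|u\|_{L^\infty H^s}\lesssim_{R,T}1$.
\end{lem}

\begin{lem}\label{l_ap2}
Let $\sigma>0$, and let $\phi\in C([0,T];H^\infty)$ solve \eqref{eq_bo} with $\|\phi_0\|_{\cB^\sigma}\leq R$. Then $\|\phi\|_{L^\infty\cB^{\sigma-1/2}}\lesssim_{R,T}1$.
\end{lem}

\begin{lem}\label{l_ap3}
Let $-\frac12<s\leq\frac12$. Let $b$ be a smooth periodic solution of \eqref{eq_bo}, and let $u\in C([0,T];H^\infty)$ solve \eqref{eq_split} with $f=0$. Suppose that $\|u_0\|_{H^s}+\|b\|_{L^\infty H^{s+1}(\T)}\leq R$. Then $\|u\|_{L^\infty H^s}\lesssim_{R,T}1$. Moreover,
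\begin{equation}\label{e_rep}
u_+(t)=U(t)u_+(0)+\cK_t(u_0,b_+(t)),
\end{equation}
where $U$ is the propagator of $u+b$, $b_+$ is the sum of the modes $n\geq1$ of $b$, and the bilinear operator $\cK_t$ defined in \eqref{d_K} satisfies
\begin{equation}\label{e_K}
\|\cK_t(w,\beta)\|_{H^s(\R)}\lesssim_{R,T}\|w\|_{H^s(\R)}\|\beta\|_{H^{s+1}(\T)} .
\end{equation}
\end{lem}

\subsection{Proof of the first estimate}
Fix $s_0\leq s$ and let $\kappa\geq1+R$. On any interval $[0,t_1]$ on which $\phi=u+b$ satisfies \eqref{e_form}, we combine \eqref{e_duh}, Lemmata \ref{l_N} and \ref{l_U}$(a)$, and Gronwall's lemma to get
\[
\sup_{t\leq t_1}\|u(t)\|_{H^{s_0}_\kappa}\leq R_1 .
\]
Here $R_1\geq R$ depends on $R$ and $T$, but not on $\kappa$. Conversely, by \eqref{e_small} we can fix $\kappa=\kappa(R,R_1)$ so large that $\|u(t)\|_{H^{s_0}_\kappa}\leq2R_1$ implies \eqref{e_form} at time $t$. By continuity, the bound holds on $[0,T']$. Thus $u$ is bounded in $H^{s_0}$, and $U$ is bounded on $H^r$ for $|r|\leq\frac12$.

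Whenever $s_0\leq r\leq s$ and $U$ is bounded on $H^r$, \eqref{e_duh}, Lemma \ref{l_N} and Gronwall's lemma bound $u$ in $H^r$. We first take $r=\min\{s,0\}$. If $s>0$, we continue with $k=0,\dots,m$. A bound for $u$ in $H^k$ bounds $\phi$ in $H^k_\ul$, so Lemma \ref{l_U}$(b)$ allows $r=\min\{s,k+1\}$. The last step reaches $r=s$. \qed

\subsection{Proof of the second estimate}
Fix $t\in[0,T]$, and put $U=U(t)$ and $A_r=\|U^*\|_{H^r\to H^r}$. By \eqref{e_duh} with $b=f=0$, we have $U\phi_0=\phi_+(t)+\phi_-(0)$. Hence
\begin{equation}\label{e_expl}
\phi(t)=2\operatorname{Re}(U\phi_0)-\phi_0 .
\end{equation}
By translation invariance, it suffices to bound $\langle\phi(t),F\rangle$ for $F=P_NG$, where $G$ is real, supported in $[0,1]$, and $\|G\|\leq1$. Such an $F$ is a Schwartz function with $\|F\|_{H^r}+\|XF\|_{H^r}\lesssim_rN^r$ for all $r\in\R$.

Let $\psi=U^*F$ and $-\sigma<r\leq\frac12$. By \eqref{e_X}, we have $X\psi=U^*XF-2tL_0\psi$. By \eqref{e_one}, $L_0$ maps $H^r$ to $H^{r-1}$ with norm $O(1+R)$. Therefore $\|\psi\|_{H^r}+\|X\psi\|_{H^{r-1}}\lesssim A_rN^r$, and so
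\[
\|P_K\psi\|+K^{-1}\|XP_K\psi\|\lesssim A_r(N/K)^r .
\]
Applying the Cauchy-Schwarz inequality separately for $|j|\leq K$ and $|j|>K$ gives
\[
\sum_j\|P_K\psi\|_{L^2(j,j+1)}\lesssim A_rK^{1/2}(N/K)^r,
\]
and hence $|\langle\phi_0,P_K\psi\rangle|\lesssim A_rK^{\frac12-\sigma}(N/K)^r$. We use $r=\frac12$ for $K>N$ and some $r=r_1\in(-\sigma,\frac12-\sigma)$ for $K\leq N$. Both sums are $O(N^{\frac12-\sigma})$. With \eqref{e_expl} we conclude
\begin{equation}\label{e_key}
\|\phi(t)\|_{\cB^{\sigma-1/2}}\lesssim_{R,T}1+A_{1/2}+A_{r_1}.
\end{equation}

Suppose first that $\sigma<\frac12$. Take $r_1=0$, so that $A_{r_1}=1$, and fix $s_0<\sigma-\frac12$. Choose $\kappa=\kappa(R)$ such that \eqref{e_form} holds at time $0$. For any $F\in H^1_+$, \eqref{e_L} and \eqref{e_rho} give
\[
\|U^*F\|_{H^{1/2}}^2\leq2\langle(L_0+\kappa)U^*F,U^*F\rangle=2\langle(L_t+\kappa)F,F\rangle\lesssim\big(1+\|\phi(t)\|_{H^{s_0}_\ul}\big)\|F\|_{H^{1/2}}^2 .
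\]
So $y=\|\phi(t)\|_{\cB^{\sigma-1/2}}$ satisfies $y\lesssim1+y^{1/2}$, and $y\lesssim1$ follows.

For $\sigma\geq\frac12$ we argue by induction in steps of $\frac13$. The estimate for $\sigma-\frac13$ bounds $\phi$ in $L^\infty H^{\sigma-7/8}_\ul$. By Lemma \ref{l_U}$(b)$, $A_r\lesssim1$ for $|r|\leq\sigma+\frac18$. Now use \eqref{e_key} with $r_1=\frac14-\sigma$. \qed

\subsection{Proof of the third estimate}
Let $s_0=s$ if $s<0$, and $s_0=-\frac14$ otherwise. Note that $\|b\|_{L^\infty}\lesssim R$. We write $\phi=u+b$ and denote the propagator of $b$ by $\tilde U$.

\emph{Step 1: The representation.} Let $L^2_+(\T)$ be spanned by the modes $n\geq0$. Let $\ell_t$ and $M^0$ be the operators $L_{b(t)}$ and $M_{b(t)}$ on this space. For $0<\theta<1$ and $\beta\in H^\infty_+(\T)$, \eqref{e_M} shows that
\[
M_b(e^{i\theta x}\beta)=e^{i\theta x}(M^0+2\theta\ell_t+\theta^2)\beta .
\]
Let $V^\theta(t,\tau)$, $0\leq\theta<1$, be the propagator of the operator in parentheses. Then
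\begin{equation}\label{e_floq}
\tilde U(t,\tau)\int_0^1e^{i\theta x}\beta_\theta\,d\theta=\int_0^1e^{i\theta x}V^\theta(t,\tau)\beta_\theta\,d\theta .
\end{equation}
Recall that $(\beta_\theta)\mapsto\int_0^1e^{i\theta x}\beta_\theta\,d\theta$ is a multiple of a unitary map from $L^2((0,1);L^2_+(\T))$ onto $L^2_+(\R)$. The proof of \eqref{e_L} also applies on $\T$ and gives $\ell_tV^0(t)=V^0(t)\ell_0$. Hence
\begin{equation}\label{e_V}
V^\theta(t)^*=e^{it\theta^2}e^{2it\theta\ell_0}V^0(t)^* .
\end{equation}
In particular, $V^\theta(t)^*$ is uniformly bounded on $H^r_+(\T)$ for $0\leq r\leq1$. By \eqref{e_M}, we also have $M^01=0$ and $i\partial_tb_+=M^0b_+$. With $\beta^{(j)}=\Pi(e^{-i(j+1)x}\beta)$, define
\begin{equation}\label{d_K}
\begin{aligned}
\cC_t(w,\beta)&:=2it\int_0^1S_{1-\theta}U(t)\,\Pi\big(w\,e^{i\theta x}V^\theta(t)^*\beta\big)\,d\theta,\\
\cK_t(w,\beta)&:=-\sum_{j\geq0}S_j\,\cC_t(w,\beta^{(j)}).
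\end{aligned}
\end{equation}

For $\psi\in H^\infty_+(\R)$ or $\psi\in H^\infty_+(\T)$, put $\Lambda\psi=2u_+D\psi+2D_+(u_-\psi)\in L^2_+(\R)$. Then $\Lambda=M_\phi-M_b$ on $H^\infty_+(\R)$, $\Lambda b_+=\cN_bu$, and $\Lambda1=0$. Set
\[
\Delta\beta:=-i\int_0^tU(t,\tau)\Lambda(\tau)V^0(\tau,t)\beta\,d\tau .
\]
Then $\Delta1=0$, and \eqref{e_duh} reads $u_+(t)=U(t)u_+(0)+\Delta b_+(t)$. So \eqref{e_rep} follows once we show that $\Delta\beta=\cK_t(u_0,\beta)$.

Let $W=U(t)\tilde U(t)^*$. Duhamel's formula gives
\[
(W-1)F=-i\int_0^tU(t,\tau)\Lambda(\tau)\tilde U(\tau,t)F\,d\tau,\qquad F\in H^\infty_+(\R).
\]
By \eqref{e_Xsa}, $U(t)^*XU(t)-\tilde U(t)^*X\tilde U(t)=2tT_{u_0}$. Duhamel's formula for the unitary groups of these two operators gives
\[
S_1(W-1)-(W-1)S_1=2it\int_0^1S_{1-\theta}U(t)T_{u_0}\tilde U(t)^*S_\theta\,d\theta .
\]
We apply both identities to $\chi_\varepsilon\beta$, where $\chi_\varepsilon(x)=\int a(\theta)e^{i\varepsilon\theta x}d\theta$, $a\in C_c^\infty(0,1)$, and $\int a=1$. By \eqref{e_floq}, as $\varepsilon\to0$,
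\[
\tilde U(\tau,t)S_\theta(\chi_\varepsilon\beta)\to e^{i\theta x}V^\theta(\tau,t)\beta\qquad\text{for }0\leq\theta<1,
\]
boundedly and locally uniformly, with all derivatives. As $u\in H^\infty(\R)$, dominated convergence shows that $(W-1)(\chi_\varepsilon\beta)\to\Delta\beta$ in $L^2$ and that
\[
S_1\Delta\beta-\Delta(e^{ix}\beta)=\cC_t(u_0,\beta).
\]
Starting from $\Delta1=0$, induction gives $\Delta\beta=\cK_t(u_0,\beta)$ for $\beta=e^{inx}$, and hence for all smooth $\beta$.

\emph{Step 2: A smoothing estimate.} We claim that
\begin{equation}\label{e_C0}
\|\cC_t(w,\beta)\|\lesssim_{R,T}\|w\|_{H^{s_0}(\R)}\|\beta\|_{L^2(\T)}.
\end{equation}
We use a Fourier restriction norm, in the sense of Bourgain \cite{Bou}, in the variable $\tau=2t\theta$, where $t>0$. Let $A=U(t)^*XU(t)$ and
\[
E(\theta):=e^{itD^2}S_\theta e^{-itD^2}=e^{it\theta^2}S_\theta e^{i\tau D}.
\]
Then $E(-\theta)wE(\theta)=w(\cdot-\tau)$ and $E(-\theta)\Pi E(\theta)=1_{\{D\geq-\tau/2t\}}=:\Pi_\tau$. Given $G\in L^2$, put $G_0=U(t)^*S_{-1}G$ and
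\[
F_1(\tau)=e^{-i\tau D}e^{i\tau\ell_0}V^0(t)^*\beta,\qquad F_2(\tau)=E(-\theta)\Pi e^{i\theta A}G_0 .
\]
By \eqref{e_V},
\begin{equation}\label{e_dual}
\langle\cC_t(w,\beta),G\rangle=i\int_\R\int_0^{2t}w(x-\tau)F_1(\tau,x)\overline{F_2(\tau,x)}\,d\tau\,dx .
\end{equation}
The function $F_1$ is Lipschitz in $\tau$ with values in $L^2(\T)$, because $b(0)$ is bounded. Since $\rho<\frac12$, it follows that $\|1_{[0,2t]}F_1\|_{L^2_x(\T)H^\rho_\tau}\lesssim\|\beta\|_{L^2(\T)}$.

To bound $F_2$, we expand $e^{i\theta A}$ by Duhamel's formula, using \eqref{e_Xsa}. With $G_1=e^{itD^2}e^{-itD_+^2}G_0$, this gives
\[
F_2(\tau)=\Pi_\tau G_1+i\,\Pi_\tau\int_0^\tau\Pi_{\tau'}\big[\phi_0(\cdot-\tau')F_2(\tau')\big]\,d\tau' .
\]
Let $\|F\|_{Y^{\pm}}=\|1_{[0,\delta]}F\|_{L^2_x\dot H^{\pm\rho}_\tau}$ with $0<\delta\leq1$. For functions supported in $[0,1]$, the norms of $\dot H^{\pm\rho}$ and $H^{\pm\rho}$ are equivalent. We use three facts.
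\begin{itemize}
\item For each spatial frequency, $\Pi_\tau$ is the indicator function of a half-line in $\tau$. So it is bounded on $Y^\pm$, as $\rho<\frac12$.
\item Multiplication by $\phi_0(x-\tau)$ maps $Y^+$ to $Y^-$ with norm $O(R)$. This is \eqref{e_rho} in the variable $\tau$, for each fixed $x$.
\item The operator $\int_0^\tau$ maps $Y^-$ to $Y^+$ with norm $O(\delta^{1-2\rho})$. This is clear for $\delta=1$ and follows in general by scaling.
\end{itemize}
The norm $\|F_2\|_{Y^+}$ is finite because $\phi_0\in L^\infty$. For small $\delta=\delta(R)$ we thus obtain $\|F_2\|_{Y^+}\lesssim\|G\|$. Since $e^{i\theta A}$ and $E(\theta)$ are unitary groups, the same bound holds on every interval of length $\delta$. Hence $\|1_{[0,2t]}F_2\|_{L^2_x(\R)H^\rho_\tau}\lesssim\|G\|$.

Finally, let $\zeta\in C_c^\infty$ equal $1$ on $[-2T,0]$. Let $I_j=[2\pi j,2\pi(j+1)]$ and $w_j=\sup_{x\in I_j}\|\zeta(\cdot-x)w\|_{H^{s_0}}$, so that $\|w_j\|_{\ell^2}\lesssim\|w\|_{H^{s_0}}$. We apply \eqref{e_rho} to the inner integral in \eqref{e_dual} and obtain
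\[
|\langle\cC_t(w,\beta),G\rangle|\lesssim\sum_jw_j\,\|1_{[0,2t]}F_1\|_{L^2_x(\T)H^\rho_\tau}\|1_{[0,2t]}F_2\|_{L^2_x(I_j)H^\rho_\tau}.
\]
The Cauchy-Schwarz inequality in $j$ proves \eqref{e_C0}.

\emph{Step 3: Summation.} Suppose that $\beta$ contains only modes $n\leq2N$, so that the sum in \eqref{d_K} has at most $2N$ terms. The $j$-th term has frequency at least $j$. Hence \eqref{e_C0} gives
\begin{equation}\label{e_KN}
\|\cK_t(w,\beta)\|_{H^r}\lesssim N^{1+r}\|w\|_{H^{s_0}}\|\beta\|_{L^2(\T)}\qquad\text{for }-\tfrac12\leq r\leq0 .
\end{equation}
For general $\beta$, we decompose dyadically and use \eqref{e_KN} with $r=-\frac12$ and $r=0$. Schur's test then proves \eqref{e_K} with $s_0$ in place of $s$.

By \eqref{e_rep} and Lemma \ref{l_U}$(a)$, we now have $\|u(t)\|_{H^{s_0}_\kappa}\leq R_1(R,T)$ as long as \eqref{e_form} holds. The continuity argument from the proof of Lemma \ref{l_ap1} bounds $u$ in $L^\infty H^{s_0}$. This settles the case $s<0$. In all cases, Lemma \ref{l_U}$(b)$ shows that $U$ is bounded on $H^r$ for $|r|\leq r_1:=s_0+1$.

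Let $0\leq s\leq\frac12$. Since $\frac12<r_1<1$, \eqref{e_prod} and \eqref{d_K} give $\|\cC_t(w,\beta)\|_{H^{r_1}}\lesssim\|w\|_{H^{r_1}}\|\beta\|_{H^{r_1}(\T)}$. Bilinear interpolation with \eqref{e_C0} yields
\[
\|\cC_t(w,\beta)\|_{H^r}\lesssim\|w\|_{H^{r+(1-r/r_1)s_0}}\|\beta\|_{H^r(\T)},\qquad 0\leq r\leq r_1 .
\]
As $s<r_1$ and $s_0<0$, there is $r_*\in(s,r_1)$ with $r_*+(1-r_*/r_1)s_0\leq s$. We have $\|S_jF\|_{H^{r_*}}\lesssim\|F\|_{H^{r_*}}+j^{r_*}\|F\|$. For $\beta$ with modes $n\leq2N$, it follows that
\begin{equation}\label{e_KN2}
\|\cK_t(w,\beta)\|_{H^{r_*}}\lesssim N^{1+r_*}\|w\|_{H^s}\|\beta\|_{L^2(\T)} .
\end{equation}
Schur's test, with \eqref{e_KN} for $r=-\frac12$ and \eqref{e_KN2}, proves \eqref{e_K}. The bound for $u$ in $H^s$ follows from \eqref{e_rep}. \qed

\section{Proof of the well-posedness results}\label{s_p}

Let $J_n$ denote convolution in $x$ with $n\varrho(n\,\cdot)$, where $\varrho\in C_c^\infty$ is real and $\int\varrho=1$.

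\subsection{Proof of Theorem \ref{t_main}}
For regular data, the classical energy method \cite{Kat,ABFS} gives a unique local solution in $H^\infty$. It rests on the estimate
\[
\tfrac{d}{dt}\|u\|_{H^k}\lesssim_k\big(\|u\|_{H^2}+\|b\|_{W^{k+1,\infty}}\big)\|u\|_{H^k}+\|f\|_{H^k},\qquad k\geq2,
\]
so the solution persists as long as it is bounded in $H^2$. Lemma \ref{l_ap1} with $s=2$ proves $(a)$.

Regular triples are dense in $\cD^{s,\sigma}_T$. Indeed, $(J_nu_0,J_nb,J_nf)$ is regular, and the associated defect is
\[
J_ng+\partial_x\big((J_nb)^2-J_n(b^2)\big).
\]
Since $H^\sigma_\ul$ is an algebra, the second term tends to zero in $C([0,T];H^{\sigma-1}_\ul)$, and $H^{\sigma-1}_\ul\subset L^\infty\cap H^m_\ul$.

It remains to show that the solutions $u_n$ converge in $C([0,T];H^s)$ whenever regular triples $(u_{0,n},b_n,f_n)$ converge to some $(u_0,b,f)\in\cD^{s,\sigma}_T$. By Lemma \ref{l_ap1}, Proposition \ref{p_stab} applies to $\phi_n=u_n+b_n$.

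Suppose that $U_n$ converges strongly to $U$ on $H^r$, where $-\frac12<r\leq s$. With this $U$, \eqref{e_duh} is a linear Volterra equation for a real-valued $u$. By Lemma \ref{l_N}, it has a solution $u\in C([0,T];H^r)$, and $\cN_{b_n}\to\cN_b$ in operator norm. Subtracting the equations gives
\[
\|u_n(t)-u(t)\|_{H^r}\leq o(1)+C\int_0^t\|u_n(\tau)-u(\tau)\|_{H^r}\,d\tau
\]
uniformly in $t$. So $u_n\to u$ in $C([0,T];H^r)$.

By Proposition \ref{p_stab}$(a)$, we may take $r=\min\{s,0\}$. If $s>0$, we continue with $k=0,\dots,m$. Convergence of $u_n$ in $H^k$ and Proposition \ref{p_stab}$(c)$ allow $r=\min\{s,k+1\}$. This proves $(b)$. \qed

\begin{rem}\label{r_rough}
Under \eqref{as_joc} alone, $b_t$ need not be a function, and we do not know whether \eqref{eq_split} is well-posed for $s\leq\frac12$. The solutions constructed in \cite{Joc} for $\frac12<s<2$ still exist on the whole interval on which $b$ and $f$ are given. Indeed, $\frac{d}{dt}\|u\|^2=-2\int(b_xu^2+fu)\,dx$ bounds $\|u\|$. The energy $\mathcal{E}=\int(\frac12u|D|u+\frac13u^3)\,dx$ satisfies
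\[
\tfrac{d}{dt}\mathcal{E}=-\langle[|D|\partial_x,b]u,u\rangle-\tfrac43\int b_xu^3\,dx-\int(|D|u+u^2)f\,dx\lesssim1+\|u\|_{H^{1/2}}^2 .
\]
Since $\|u\|_{L^3}^3\lesssim\|u\|^2\|u\|_{H^{1/2}}$, this bounds $u$ in $H^{1/2}$. By \cite[Section 6.2]{Joc}, strong solutions exist and obey an $H^s$ bound on time intervals whose length depends only on $b$, $f$ and this norm. So the local theory can be iterated.
\end{rem}

\subsection{Well-posedness in Theorem \ref{t_per}}
Let $s>-\frac12$ and $\sigma\geq s+1$. By \cite{GKT}, the periodic solution map is continuous from $H^\sigma(\T)$ to $C([0,T];H^\sigma(\T))$ for every $T$, and it preserves $H^\infty(\T)$. If $\sigma>\frac32$, we apply Theorem \ref{t_main} with $b$ the periodic solution and $f=g=0$.

Let $\sigma\leq\frac32$, so that $s\leq\frac12$. Consider smooth data $u_{0,n}+b_{0,n}$ that converge in $H^s(\R)+H^\sigma(\T)$. Then $b_n$ converges in $C([0,T];H^\sigma(\T))$, and we have to show that $u_n$ converges in $C([0,T];H^s)$.

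By Lemma \ref{l_ap3}, Proposition \ref{p_stab} applies to $u_n+b_n$ and to $b_n$. The propagators $U_n$ are bounded on $H^{\pm(s_0+1)}$, so they converge strongly on $H^s$. Hence the first term in \eqref{e_rep} converges.

For the second term, \eqref{e_K} and density reduce the claim to the convergence of $\cK_{t,n}(w,\beta)$ for a fixed $w\in H^\infty$ and a fixed trigonometric polynomial $\beta$. In view of \eqref{e_KN2}, convergence in $L^2$ suffices. By \eqref{e_floq} and the strong convergence of $\tilde U_n$, the functions $\theta\mapsto V_n^\theta(t)^*\beta^{(j)}$ converge in $L^2((0,1);L^2(\T))$, uniformly in $t$. Multiplication by $w$ maps $L^2(\T)$ to $L^2(\R)$, and $U_n$ converges strongly. So each of the finitely many terms in \eqref{d_K} converges in $C([0,T];L^2)$. \qed

\subsection{Proof of Theorem \ref{t_bdd}$(a)$, $(b)$ and Corollary \ref{c_bdd}}
Let $\phi_0\in\cB^\sigma$, and let $\chi\in C_c^\infty$ with $\chi(0)=1$. The data $J_n(\chi(\cdot/n)\phi_0)\in H^\infty$ are bounded in $\cB^\sigma$ and tend to $\phi_0$ in $\cS'$. For any sequence with these properties, Lemma \ref{l_ap2} and Proposition \ref{p_stab}$(b)$ show that the solutions converge in $C([0,T];\cS')$. The limit depends only on $\phi_0$ and satisfies \eqref{e_bdd}; this defines $\Psi(\phi_0)$.

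The topology of $\cS'$ is metrizable on balls of $\cB^\sigma$ and of $\cB^{\sigma-1/2}$. A diagonal argument therefore gives the stated continuity. If $\sigma>\frac12$, the approximating solutions are bounded in $L^2_\ul$ and converge in $C([0,T];L^2_{\mathrm{loc}})$. So the limit solves \eqref{eq_bo}.

For $(b)$, we may assume $\alpha<1$. The function $J_n\phi$ is regular, with defect $g_n=\partial_x((J_n\phi)^2-J_n(\phi^2))$. This expression does not change when a constant is subtracted from $\phi$. Subtracting $\phi(t,x)$, as in \cite{CET}, gives $|g_n(t,x)|\lesssim n^{1-2\alpha}\to0$. By Proposition \ref{p_stab}, $J_n\phi$ has the same limit as the solutions used to define $\Psi(\phi(0))$.

We turn to the corollary. Since $C_b^\infty=\bigcap_\sigma\cB^\sigma$, existence and uniqueness follow from $(a)$ and $(b)$. For $\sigma>1$, \eqref{e_bdd} bounds the solutions in $C^{\sigma-1}$. So the convergence in $(a)$ is locally uniform in $(t,x)$.

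Let $\phi_{0,n}\to\phi_0$ in $C_b^\infty$, and let $x_n$ be arbitrary. Along a subsequence, $\phi_{0,n}(\cdot+x_n)$ and $\phi_0(\cdot+x_n)$ have a common limit in $\cS'$. As $\Psi$ commutes with translations, $\Psi(\phi_{0,n})(t,x_n)-\Psi(\phi_0)(t,x_n)\to0$ uniformly for $|t|\leq T$. So the solutions converge uniformly in $x$, and then in $C_b^\infty$ by interpolation with \eqref{e_bdd}.

If $\phi_0$ is almost periodic, then $\varphi\mapsto\Psi(\varphi)(t,0)$ is continuous on the compact hull of $\phi_0$. Evaluating it along the translates of $\phi_0$ shows that $\phi(t)$ is almost periodic. In the quasi-periodic case, take $h(t,y)=\Psi(h_0(y+\omega\,\cdot))(t,0)$. \qed

\section{Counterexamples}\label{s_ce}

We complete the proof of Theorem \ref{t_per} and prove Theorem \ref{t_bdd}$(c)$. For $s<-\frac12$ there is a known obstruction; see \cite{KLV}. As $c\to\infty$, the solitons $-2c/(1+c^2(x+ct)^2)$ converge in $H^s(\R)$ at $t=0$, but at no other time. The other cases are covered by the following statement.

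\begin{pro}\label{p_ill}
Let $t>0$. Suppose that $s>-\frac12$ and $\sigma<s+1$, or that $s=-\frac12$. Then there are smooth data tending to zero in $H^s(\R)+H^\sigma(\T)$ whose solutions are unbounded in this space at time $t$.
\end{pro}

\subsection{The case $\sigma<s+1$}
We let a long wave shift the phase of a short one, an idea of Koch and Tzvetkov \cite{KT}. Let $b$ be the periodic solution with datum $\delta N^{-\sigma}\cos(Nx)$. Let $u_0=a:=\delta\lambda^{-1/2}\chi(\cdot/\lambda)$, where $\lambda\geq1$, $\chi\in\cS$ is real, $\|\chi\|=1$, and $\hat\chi$ is supported in $[-\frac12,\frac12]$. The datum has size $O(\delta)$.

The function $\gamma=1-2tb_x$ solves $\gamma_t+\cH\gamma_{xx}+2(b\gamma)_x=0$. Hence $v=a\gamma$ satisfies
\[
v_t+\cH v_{xx}+(v^2)_x+2(bv)_x=[\cH\partial_x^2,a]\gamma+2a_xb\gamma+(v^2)_x .
\]
Fix $\delta$ and $N$, and let $\lambda\to\infty$. Expanding $\gamma$ in a Fourier series shows that the right-hand side is $O(\lambda^{-1/2})$ in $L^2$, locally uniformly in time. Since $(b+v)_x$ is bounded, the $L^2$ energy estimate gives $\|u(t)-v(t)\|\to0$.

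The terms $a\hat\gamma_ne^{inx}$ have essentially disjoint frequency supports. Restricting to finitely many of them, we obtain
\[
\liminf_{\lambda\to\infty}\|u(t)\|_{H^s}\gtrsim\delta\|\gamma(t)\|_{H^s(\T)}\gtrsim\delta tN^{s+1}\|b(t)\|_{L^2(\T)}\sim\delta^2tN^{s+1-\sigma}.
\]
Here we used that $b(t)$ is $2\pi/N$-periodic, has mean zero, and has constant $L^2$ norm. Now choose $\delta$ small, then $N$ large, and then $\lambda$ large. \qed

\subsection{The case $s=-\frac12$}
As on the torus \cite{GKT}, we use small data whose Lax operator has a negative eigenvalue. The corresponding soliton is then extracted as in \cite{GGM1}.

Let $\hat\phi_0(\xi)=-\varepsilon\eta(|\xi|)$, where $\eta\in C_c^\infty(\frac12,2N)$, $0\leq\eta\leq1$, and $\eta=1$ on $[1,N]$. Take $\varepsilon=(\log N)^{-3/4}$. Then $\|\phi_0\|_{\dot H^{-1/2}}^2\lesssim\varepsilon^2\log N\to0$. For $\hat F=\xi^{-1}1_{[1,N]}$ and large $N$,
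\[
\langle L_0F,F\rangle\leq\log N-c\varepsilon(\log N)^2<0 .
\]
The operator $T_{\phi_0}$ is relatively compact, so $L_0$ has an eigenvalue $\lambda<0$. Fix such an $N$.

Let $\psi\neq0$ be an eigenfunction. Then $\psi\in H^\infty_+$ and $(\lambda-\xi)\hat\psi=\widehat{\phi_0\psi}$ for $\xi>0$. So $\hat\psi$ is smooth and rapidly decaying on $[0,\infty)$, and $\langle\psi,\phi_+(0)\rangle=\sqrt{2\pi}\lambda\hat\psi(0+)$. Moreover, $\hat\psi(0+)\neq0$, as observed by Wu \cite{Wu}. Otherwise $X\psi\in L^2_+$, and the imaginary part of $\langle X\psi,(L_0-\lambda)\psi\rangle=0$ gives $\psi=0$. We may therefore take $\psi\neq0$ to be the orthogonal projection of $\phi_+(0)$ onto the eigenspace.

Put $W(t)=e^{2it\lambda D}U(t)$. By \eqref{e_X},
\begin{equation}\label{e_W}
XW(t)=W(t)\big(X+2t(L_0-\lambda)\big)\quad\text{on }\cZ .
\end{equation}
Dividing by $t$, we see that $W(t)(L_0-\lambda)F\rightharpoonup0$ as $t\to\infty$ for all $F\in\cZ$. As $\cZ$ is a core for $L_0$, this implies $W(t)(\phi_+(0)-\psi)\rightharpoonup0$.

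Choose $\tilde\psi\in\cZ$ with $\Pi\tilde\psi=\psi$. By \eqref{e_W}, $\|\Pi XW(t)\tilde\psi\|=\|\Pi X\tilde\psi\|$. The Fourier transform of $W(t)\tilde\psi$ is continuous. It equals $\hat\psi(0+)$ at $\xi=0$, since $U(t)$ is the identity on $L^2_-$. Hence, uniformly in $t$,
\[
|\widehat{W(t)\psi}(\xi)-\hat\psi(0+)|\lesssim\xi^{1/2}\qquad\text{for }\xi>0 .
\]
The same bound holds for every weak limit of $e^{2it\lambda D}\phi_+(t)=W(t)\phi_+(0)$ as $t\to\infty$. No such limit lies in $\dot H^{-1/2}$.

Finally, consider the rescaled solutions $\phi^\mu(t,x)=\mu\phi(\mu^2t,\mu x)$. They satisfy $\|\phi^\mu(0)\|_{H^{-1/2}}\leq\|\phi_0\|_{\dot H^{-1/2}}$, which is as small as we like. For fixed $t>0$, weak lower semicontinuity gives
\[
\|\phi^\mu(t)\|_{H^{-1/2}}^2=\int_\R\frac{|\hat\phi(\mu^2t,\xi)|^2}{|\xi|+\mu^{-1}}\,d\xi\to\infty\qquad\text{as }\mu\to\infty .
\]
This proves Proposition \ref{p_ill}, and with it Theorem \ref{t_per}. \qed

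\subsection{Proof of Theorem \ref{t_bdd}$(c)$}
We superpose chirps that focus at time $1$, as in the dispersive blow-up of Bona and Saut \cite{BS}. The divergence below is a nonlinear effect: it is quadratic in the amplitudes.

Fix $G$ with $\hat G\in C_c^\infty(-\infty,0)$ whose entire extension satisfies $G(-i)=1$. Put $F=G/(x+i)\in\cS$, so that $F_+=1/(x+i)$. For a real datum $\varphi\in C_c^\infty$ with solution $\phi$, let $\psi=U(1)^*F\in\cZ\cap H^\infty$ and $e(\varphi)=\langle D_+\psi,\psi\rangle$. By \eqref{e_X} and $U(1)^*G=G$,
\[
(X+2L_\varphi+i)\psi=G,\qquad \psi_+-\frac1{x+i}=\psi-F\in\cZ .
\]
By \eqref{e_L}, $\langle L_{\phi(1)}F,F\rangle=\langle L_\varphi\psi,\psi\rangle$. Therefore
\begin{equation}\label{e_poi}
\int_\R\frac{\phi(1,x)}{1+x^2}\,dx\geq e(\varphi)-C(1+\|\varphi\|_{L^\infty}).
\end{equation}

Fix $0\neq\chi\in C_c^\infty(-2,-1)$ with $0\leq\chi\leq1$, and let $w_N=\varepsilon\cos(x^2/4)\chi(x/N)$. We claim that there are $c,\varepsilon_0>0$ such that, whenever $\|\varphi\|_{L^\infty}\leq\varepsilon_0$ and $0<\varepsilon\leq\varepsilon_0$,
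\begin{equation}\label{e_step}
e(\varphi+w_N)\geq e(\varphi)+c\varepsilon^2\qquad\text{for all large }N .
\end{equation}
Granting this, we start from $\varphi=0$ and successively add chirps with disjoint supports and amplitudes $\varepsilon_0j^{-1/2}$. The data converge uniformly, while $e\to\infty$. By \eqref{e_poi}, this proves $(c)$.

To prove \eqref{e_step}, let $\psi_N$ correspond to $\varphi_N=\varphi+w_N$. Then $d=\psi_N-\psi\in L^2_+$ satisfies
\begin{equation}\label{e_d}
(X+2L_{\varphi_N}+i)d=-2\Pi(w_N\psi_+).
\end{equation}
For large $N$ we have $\|\varphi_N\|_{L^\infty}\leq\varepsilon_0$ and $\|d\|\leq2\|w_N\psi_+\|\leq C\varepsilon N^{-1/2}$. Here and below, $C$ and $c$ depend only on $\chi$.

We test \eqref{e_d} with $\zeta=e^{-ix^2/4}\chi(x/N)$. We have $\|\zeta\|\sim N^{1/2}$ and $\|(X+2D)\zeta\|\lesssim N^{-1/2}$. With $Q=1_{\{N/4\leq D\leq2N\}}$, non-stationary phase gives $\|(1-Q)\zeta\|=O(N^{-1})$. So the left-hand side of \eqref{e_d} contributes
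\[
\big|\langle d,(X+2D-i)\zeta\rangle+2\langle\varphi_Nd,\Pi\zeta\rangle\big|\leq CN^{1/2}\|Qd\|+C\varepsilon_0\varepsilon+o(1).
\]
The right-hand side contributes
\[
2\varepsilon\Big|\int\cos(x^2/4)e^{ix^2/4}\frac{\chi(x/N)^2}{x+i}\,dx\Big|+o(1)=\varepsilon\int\frac{\chi(y)^2}{|y|}\,dy+o(1).
\]
For small $\varepsilon_0$, it follows that $N^{1/2}\|Qd\|\geq c\varepsilon$ for large $N$. Since $N^{1/2}\|Q\psi\|\to0$, the frequencies in $[N/4,2N]$ contribute at least $c\varepsilon^2$ to $e(\varphi_N)$, after decreasing $c$. Since $\psi_N\to\psi$ in $L^2$, the frequencies below $N/4$ contribute at least $e(\varphi)-o(1)$. This proves \eqref{e_step}. \qed

\end{document}
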